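\documentclass{amsbook}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmub}{Theorem on Uniform Bounds}
\newtheorem*{thmpc}{Theorem on Polydisk Covers}
\newtheorem*{thmr}{Rigidity Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\disk}{\mathbb D}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Xc}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\bU}{\mathbf U}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}
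\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\setminus}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\frontmatter

\title{Laminational rigidity of infinitely primitively
renormalizable polynomials of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F25; Secondary 37F20, 37F10}
\keywords{Complex dynamics; laminations; connectedness locus;
renormalization; rigidity}

\begin{abstract}
The lamination of a complex polynomial records which external rays land
together. A laminational model of a parameter space is exact at a
polynomial only if no other polynomial has the same lamination. In degree
three this can fail for infinitely renormalizable polynomials.

We prove that it never fails along primitive renormalizations. In every
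degree, a nested sequence of primitive copies in the connectedness locus,
with periods tending to infinity, shrinks to a single polynomial. The Julia
set of this polynomial is a dendrite. There is no restriction on the
combinatorics or on the number of critical points. The proof uses a priori
bounds that depend only on the degree, and it places primitive copies inside
branched covers of a polydisk with boundedly many sheets.
\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}

Write $\Poly_d$ for the \textbf{parameter space} of monic centered complex
polynomials of degree $d\ge2$. Its \emph{connectedness locus} $\Mc_d$ is
formed by the polynomials $P$ whose filled Julia set $K(P)$, or equivalently
whose Julia set $J(P)$, is connected. A polynomial in $\Mc_d$ is
\emph{dendritic} if all its cycles in $\C$ are repelling. Blokh,
Oversteegen, Ptacek and Timorin \cite{BOPT} built local ``pinched
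polydisk'' models for spaces of dendritic polynomials.

A model of this kind sees a polynomial only through its lamination. To
return from the model to the parameter space, one has to know when the
lamination determines the polynomial. For $d=2$, the claim that it does so
for every dendritic polynomial is a form of the MLC conjecture. For $d=3$
the claim is false \cite{Hen}.

In this paper we prove the claim for all infinitely primitively
renormalizable polynomials. Our interest is in degrees $d\ge3$, where
several critical points interact, although the proofs do not exclude $d=2$.
We assume familiarity with polynomial-like maps and extremal length
\cite{DH85,McM}.

\section{Laminations}

The \emph{rational lamination} $\la(P)$ of $P\in\Mc_d$ is the equivalence
relation on $\mathbb Q/\Z$ that identifies the angles of external rays with
a common landing point. If $P$ is dendritic, then $\la(P)$ generates a
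closed equivalence relation $\sim_P$ on the circle, whose quotient
$J_{\sim_P}$ is a dendrite. Multiplication by $d$ induces a self-map of
$J_{\sim_P}$, the \emph{topological polynomial} of $P$.

\begin{thm}[Kiwi \cite{Kiwi}]\label{t:kiwi}
If $P$ is dendritic, then there is a monotone map $J(P)\to J_{\sim_P}$
semiconjugating $P$ to its topological polynomial. The fiber of this map
through a periodic or preperiodic point is a singleton.
\end{thm}

\section{Primitive copies}

A \emph{center} is a hyperbolic postcritically finite polynomial
$P_0\in\Mc_d$. It is \emph{primitive} if its bounded Fatou components have
pairwise disjoint closures. Following Inou and Kiwi \cite{IK}, we associate
with a primitive center the \emph{primitive copy}
$$\Cc(P_0)=\{P\in\Mc_d:\la(P)\supset\la(P_0)\}.$$
For $d=2$ these are the primitive small Mandelbrot sets. In the dynamical
plane of $P\in\Cc(P_0)$, each bounded Fatou component of $P_0$ is replaced
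by a continuum, called a \emph{small Julia set} (see Theorem~\ref{t:iksw}).

\begin{dfn}[Primitive towers]
A \emph{primitive tower} is a sequence of primitive centers $P_n\in\Mc_d$
such that $\Cc(P_1)\supset\Cc(P_2)\supset\cdots$ and the least period of a
superattracting cycle of $P_n$ in $\C$ tends to infinity. The polynomials in
$\bigcap_n\Cc(P_n)$ are called \emph{infinitely primitively renormalizable}.
\end{dfn}

Any number of satellite renormalizations may occur between two consecutive
terms of a tower. Most of our work concerns \emph{cyclic} centers, by which
we mean centers whose finite critical values all belong to one cycle. The
period of that cycle is the \emph{period} of the center. The general case is
reduced to this one at the end.

\section{Previous work}

Laminational models in degree higher than two are developed in
\cite{BOPT,BOTW,BOT}. Kozlovski and van Strien \cite{KvS} extended the
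theorem of Yoccoz to all degrees: for non-renormalizable polynomials without
neutral cycles, they proved local connectivity and quasiconformal rigidity.
Rigidity within the class of real polynomials with real critical points is
due to Kozlovski, Shen and van Strien \cite{KSS}.

Infinitely renormalizable complex polynomials have been studied mostly in
the quadratic family, under assumptions on the combinatorics. Lyubich
\cite{Lyu} treated high combinatorics, Kahn \cite{Kahn} bounded primitive
combinatorics, and Dudko and Lyubich \cite{DL} all bounded combinatorics.
Kahn and Lyubich \cite{KL2,KL3,KL4} obtained bounds for several classes of
unbounded primitive combinatorics; see the survey \cite{Dud}. In higher
degrees, Cheraghi \cite{Che} proved rigidity for a class of unicritical
polynomials, and Adams \cite{Ad} proved bounds for bounded primitive
combinatorics. In the opposite direction, Henriksen \cite{Hen} used an
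infinite sequence of satellite renormalizations to find non-conjugate cubic
polynomials with the same rational lamination. Further failures of rigidity
are discussed in \cite{Wang}.

Copies in $\Mc_d$ were studied by Inou and Kiwi \cite{IK} and by Shen and
Wang \cite{SW}, and we rely on both papers. Inou \cite{Inou} showed that
straightening maps are discontinuous when critical orbits interact. This is
one reason why arguments from the parameter plane do not carry over to
$\Mc_d$. We know of no published rigidity theorem for arbitrary primitive
combinatorics with several critical points.

\section{Overview of the method}

The first step takes place in the dynamical plane.

\begin{thmub}
For every $d$ there is $\e>0$ with the following property. Let
$P_0\in\Mc_d$ be a cyclic primitive center of period $q\ge2$, and let
$P\in\Cc(P_0)$. Then each periodic small Julia set of $P$ is the filled
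Julia set of a polynomial-like map $P^q:U'\to U$ such that
$\md(U\sm\ol{U'})\ge\e$ and $U$ avoids the other periodic small Julia sets.
\end{thmub}

We work in the near-degenerate regime introduced by Kahn \cite{Kahn}. If
the bound fails, then two small Julia sets are joined by a very wide
rectangle. We surround this pair by a disk that contains boundedly many
periodic small Julia sets and has a relatively distant boundary. The disk
comes from the geometric proof of the planar separator theorem
\cite{MTTV,HP}, combined with two theorems of Kahn and Lyubich \cite{KL}.
Its pullback is again a disk, and a comparison of Dirichlet integrals shows
that the rectangle lifts to a rectangle joining the same pair. Repeated
lifting contradicts expansion.

We prove these bounds also for polynomials whose critical orbits follow the
renormalization only for a long finite time. This leads to a statement about
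the parameter space. Let $g_P$ be the Green function of $K(P)$, and let
$g(P)$ be its largest value at a critical point, so that $\Mc_d=\{g=0\}$.

\begin{thmpc}
For every $d$ there is $N$ with the following property. Let $P_0\in\Mc_d$ be
a cyclic primitive center of period $q\ge2$. Then there are a complex
manifold $\Omega$ of dimension $d-1$, possibly disconnected, a proper
holomorphic map $\Phi:\Omega\to\disk^{d-1}$ with finite fibers and of degree
at most $N$, and a holomorphic map $\pi:\Omega\to\Poly_d$, such that
$$\Cc(P_0)\subset\pi\bigl(\Phi^{-1}(\tfrac12\disk^{d-1})\bigr)
\qquad\text{and}\qquad\pi(\Omega)\subset\{g\le Nd^{-q}\}.$$
\end{thmpc}

By the pigeonhole principle, every critical orbit of the renormalization
almost closes up after boundedly many returns. The coordinates of $\Phi$
measure the errors. The uniform bounds make $\Phi$ proper, and its zeros are
postcritically finite polynomials of bounded relative complexity, which can
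be counted. No continuity of straightening is needed.

\section{Main applications}

The main result of the paper is the following.

\begin{thmr}
Let $(P_n)$ be a primitive tower of any degree. Then $\bigcap_n\Cc(P_n)$
consists of a single polynomial $P$. This polynomial is dendritic, its Julia
set is a dendrite, and $P|_{J(P)}$ is topologically conjugate to its
topological polynomial.
\end{thmr}

Thus an infinitely primitively renormalizable polynomial is the only point
of $\Mc_d$ with its rational lamination. Every model that distinguishes
laminations, such as the local models of \cite{BOPT}, has a one-point fiber
there. Moreover, such a polynomial is a limit of hyperbolic polynomials with
connected Julia sets, since $P_n\to P$.

By Henriksen's example, primitivity cannot be dropped. Our definition also
requires every critical orbit to enter small Julia sets of all generations.
Polynomials in which only some critical orbits do so are not treated here.

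\section{Organization of the paper}

In Chapter~\ref{c:nests} we introduce nests of disks and prove uniform
bounds for them. In Chapter~\ref{c:copies} we apply these bounds to
primitive copies and construct the polydisk covers. In Chapter~\ref{c:appl}
we prove the Rigidity Theorem.

\chapter{Nests of disks: general properties}\label{c:nests}

\section{Extremal width}

In this section we fix notation and quote two results from \cite{KL}. A
\emph{disk} is a bounded simply connected domain in $\C$. We write $\Dc(u)$
for the Dirichlet integral of a function $u$. For disjoint closed sets
$E,E'\subset\wh\C$, let $\W(E,E')$ be the extremal width of the family of
curves joining them. It equals the infimum of $\Dc(u)$ over functions with
$u=0$ on $E$ and $u=1$ on $E'$, and it is subadditive in $E'$. If $A$ is a
Jordan disk and $\ol A$ lies in a disk $V$, then
$\W(\ol A,\partial V)=1/\md(V\sm\ol A)$.

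\begin{thm}[Quasi-Additivity Law \cite{KL}]\label{t:qa}
Let $A_1,\dots,A_n$ be Jordan disks whose closures are pairwise disjoint
and lie in a disk $V$. Set
$$X=\W\Bigl(\bigcup_j\ol{A_j},\partial V\Bigr),\quad
Y=\sum_j\W(\ol{A_j},\partial V),\quad
Z=\sum_j\W\Bigl(\ol{A_j},\partial V\cup\bigcup_{i\ne j}\ol{A_i}\Bigr).$$
If $Y$ exceeds a constant depending only on $n$, then $Y^2\le2XZ$.
\end{thm}

\begin{thm}[Covering Lemma \cite{KL}]\label{t:cov}
Let $A\Subset\Delta\subset V$ and $\wt A\Subset\wt\Delta\subset\wt V$ be
disks. Suppose that a holomorphic map sends $\wt A$, $\wt\Delta$, $\wt V$
properly onto $A$, $\Delta$, $V$, with degree at most $D$ on $\wt\Delta$ and
at most $N$ on $\wt V$. Let $\mu=1/\W(\ol{\wt A},\partial\wt V)$ and
$0<\eta<1$. If $\md(\Delta\sm\ol A)>\eta\mu$, and $\mu$ is less than a
constant depending only on $\eta$ and $N$, then
$\md(V\sm\ol A)<2\eta^{-1}D^2\mu$.
\end{thm}

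Let $A$ and $B$ be Jordan disks with disjoint closures, and set
$C=\W(\ol A,\ol B)$. We identify the annulus
$\Ac=\wh\C\sm(\ol A\cup\ol B)$ with the flat cylinder
$(\R/C\Z)\times(0,1)$, with $A$ at the bottom. The second coordinate is
called the \emph{height}.

\begin{dfn}[Rectangles and strips]
A \emph{rectangle of width $w$ joining $A$ and $B$} is a conformally
embedded copy of $(0,w)\times(0,1)$ in $\Ac\sm\{\infty\}$ whose horizontal
sides lie on $\partial A$ and $\partial B$, respectively. A \emph{strip} is
a subset $I\times(0,1)$ of $\Ac$, where $I$ is an arc.
\end{dfn}

\begin{lem}\label{l:strip}
A rectangle of large width $w$ joining $A$ and $B$ contains a strip of
width $w-O(1)$.
\end{lem}

\begin{proof}
Let $z$ be the coordinate of the rectangle and $\zeta$ the flat coordinate
of $\Ac$. The harmonic function $\im(\zeta-z)$ is bounded by $1$ and
vanishes on the horizontal sides. Hence $|d\zeta/dz-1|=O(e^{-\pi s})$ at
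distance $s\ge1$ from the vertical sides. So $\zeta-z$ stays within $O(1)$
of a constant on $[1,w-1]\times(0,1)$, and the image of this set contains
the required strip.
\end{proof}

\section{Nests and their collars}

Let $P$ be a polynomial of degree $d$; its Julia set may be disconnected.
By critical values we mean finite critical values.

\begin{dfn}[Nests]\label{d:nest}
A \emph{nest of period $q\ge2$} is a sequence of smoothly bounded Jordan
disks $U_0,\dots,U_q$ such that $U_{i+1}$ is a component of $P^{-1}(U_i)$,
the closures of $U_0,\dots,U_{q-1}$ are pairwise disjoint,
$\ol{U_q}\subset U_0$, and $F=P^q$ has degree $D\ge2$ on $U_q$. We call $D$
the \emph{degree} of the nest.

Let $U^k$ be the $k$-th preimage of $U_0$ under $F|_{U_q}$, and let
$K=\bigcap_kU^k$. For $0\le i<q$ set $U_i^k=U_i\cap P^{-i}(U^k)$, and let
$\bU^k=\bigcup_iU^k_i$. The nest has \emph{depth at least $M$} if all
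critical values of $P$ lie in $\bU^M$.
\end{dfn}

Since $U_1,\dots,U_q$ are disjoint, $D\le2^{d-1}$. If the depth is at least
$M$ and $k\le M$, then the sets $U^k_i$ are Jordan disks with disjoint
closures. We call them the \emph{disks of level $k$}. For $k<M$, each disk
$A$ of level $k$ contains one disk $A'$ of level $k+1$, and $F:A'\to A$ has
degree $D$.

\begin{dfn}[Collars]
A \emph{collar} of a disk $A$ of level $k$ is a disk $\Delta\supset\ol A$
disjoint from the other closed disks of level $k$. Its \emph{width} is
$\W(\ol A,\partial\Delta)$. Its \emph{potential} is the extremal function
equal to $1$ on $\ol A$ and to $0$ outside $\Delta$. Let $\ell_k$ be the
infimum of the numbers $\ell$ such that every disk of level $k$ has a collar
of width less than $\ell$.
\end{dfn}

Clearly $\ell_{k+1}\le\ell_k$. Suppose that the depth is at least $k+1$ and
$0\le n\le q$. Then $P^n$ sends distinct disks of level $k+1$ into distinct
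disks of level $k$. Let $A$ have level $k$ and let $V\supset A$ be a disk.
The \emph{pullback of $V$ along the nest} by $P^n$ is the component of
$P^{-n}(V)$ containing the disk of level $k+1$ that is sent into $A$. The
pullback of $A$ itself has degree at most $D$.

\begin{lem}\label{l:basic}
Suppose that the depth is at least $k+1$ and $0\le n\le q$.
\begin{enumerate}
\item The critical values of $P^n$ lie in $\bU^k$. If a disk $V$ meets at
most $N$ disks of level $k$, then every component of $P^{-n}(V)$ is a disk
mapped with degree at most $2^{(d-1)N}$.
\item If $\Delta$ is a collar of a disk $A$ of level $k$, then every
component of $P^{-n}(\Delta)$ contains exactly one component of
$P^{-n}(\ol A)$.
\item If some disk of level $k$ has a collar of width $\omega$, then
$\ell_{k+1}\le D\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
For a critical point $c$, the points $P(c),\dots,P^q(c)$ lie in distinct
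disks of level $k$. So $c$ is met at most $N$ times when $V$ is pulled back,
which gives (1). Claim (2) holds since $\Delta\sm A$ contains no critical
values of $P^n$. The pullbacks of a collar along the nest, for
$n=0,\dots,q-1$, are collars of all the disks of level $k+1$. This
gives (3).
\end{proof}

By Koebe's theorem, $\wh\C\sm\ol{\bU^k}$ is conformally equivalent, by a map
fixing $\infty$, to the complement of $q$ disjoint closed round disks. We
call this picture the \emph{round model} of level $k$.

\begin{lem}\label{l:rect}
There is an absolute constant $c_1$ with the following property. If all
collars of all disks of level $k$ have width at least $\omega\ge c_1$, then
some two disks of level $k$ are joined by a rectangle of width at least
$\omega/c_1$ that avoids $\ol{\bU^k}$.
\end{lem}

\begin{proof}
Work in the round model, and let $\ol\disk$ be its smallest disk. Each of
the other disks that meets $\{|z|\le2\}$ reaches beyond this set and
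contains a unit disk lying in $\{|z|\le4\}$. So there are at most $16$ of
them. The component of their complement in $\{|z|<2\}$ that contains
$\ol\disk$ is a collar. By subadditivity, one of them, say $B$, satisfies
$\W(\ol\disk,B)\ge\omega/16-O(1)$.

The vertical segments of the annulus between $\ol\disk$ and $B$ are circular
arcs, whose Euclidean length increases as we move away from the shortest
one. The arcs longer than $1/10$ have total width $O(1)$, as the Euclidean
metric on $\{|z|<1.1\}$ shows. The remaining arcs form a rectangle. It
avoids the other disks, because three disjoint disks of radius at least $1$
cannot all meet a set of diameter $1/10$.
\end{proof}

\section{Remote disks}

In this section $\ell$ is a large number, and constants may depend on $d$.

\begin{dfn}[Remote disks]
A disk $V$ is \emph{$(\theta,N)$-remote} from a disk $A$ of level $k$ if
$\ol A\subset V$, the disk $V$ meets at most $N$ disks of level $k$, and
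$\W(\ol A,\partial V)\le\theta\ell$.
\end{dfn}

\begin{lem}\label{l:pull}
Suppose that the depth is at least $k+1$, that $\ell>\ell_k$, and that $V$
is $(\theta,N)$-remote from a disk $A$ of level $k$, where $\theta<D^{-2}$.
Let $\wt A\subset\wt V$ be the pullbacks of $A\subset V$ along the nest by
$P^n$, $n\le q$. If $\ell$ is large in terms of $\theta$ and $N$, then
$\W(\ol{\wt A},\partial\wt V)\le2D\sqrt\theta\,\ell$.
\end{lem}

\begin{proof}
Intersecting a collar of $A$ with $V$, we get a collar $\Delta\subset V$ of
width less than $2\ell$. If the conclusion fails, then the number $\mu$ of
Theorem~\ref{t:cov} is less than $1/(2D\sqrt\theta\,\ell)$. By
Lemma~\ref{l:basic}, that theorem applies with $\eta=D\sqrt\theta$. It gives
$\md(V\sm\ol A)<1/(\theta\ell)$, a contradiction.
\end{proof}

The next lemma is what makes our estimates independent of the period. The
choice of the annulus in its proof follows Har-Peled \cite{HP}.

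\begin{lem}\label{l:remote}
For every $\theta>0$ there are $N$ and $L$ with the following property.
Suppose that $k\ge1$, the depth is at least $k$, and
$\ell>\max(L,\ell_{k-1})$. Then every disk of level $k$ has a
$(\theta,N)$-remote disk whose boundary avoids $\ol{\bU^k}$.
\end{lem}

\begin{proof}
It suffices to find, for an arbitrarily small $\theta$, such a remote disk
for \textbf{one} disk of level $k-1$. Indeed, by Lemma~\ref{l:pull} its
pullbacks along the nest serve all disks of level $k$.

Fix a large integer $s$. If $q\le s^2$, then a very large round disk will
do. Otherwise pass to the round model of level $k-1$. Normalize it so that
$\ol\disk$ is a smallest closed round disk containing at least $s^2$ centers
of model disks. Then $\{|z|\le3\}$ contains $O(s^2)$ centers. Consider the
model disks meeting $\{|z|\le2\}$. At most $16$ of them have radius at least
$1$. There are $O(s^2)$ others, and their total area is $O(1)$, so the sum
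of their radii is $O(s)$.

Cut $\{1\le|z|\le2\}$ into $s$ closed annuli of thickness $1/s$. A disk of
radius $r$ meets at most $2rs+2$ of them. Hence one of these annuli,
$T=\{t\le|z|\le t+1/s\}$, meets only $O(s)$ model disks. Let $\mathcal I$ be
the family of model disks contained in $\{|z|<t\}$. For large $s$ we have
$s^2/2\le|\mathcal I|=O(s^2)$. Let $V$ be a Jordan disk slightly larger than
the union of $\{|z|\le t+1/s\}$ and the model disks meeting this set. It
contains $O(s^2)$ model disks, and its closure avoids the others.

Let $\psi$ be the radial function equal to $1$ for $|z|\le t$, equal to $0$
for $|z|\ge t+1/s$, and linear in between. For each model disk meeting $T$,
take the potential $\chi_j$ of a collar of width less than $\ell$. The
function $\min(\psi,1-\max_j\chi_j)$ equals $1$ on the disks of
$\mathcal I$ and vanishes on the other model disks and outside $V$. Its
Dirichlet integral is $O(s\ell)$. Since it is constant on each model disk,
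it can be transferred, together with $V$, to the plane of $P$.

Apply Theorem~\ref{t:qa} in the plane of $P$ to the disks of $\mathcal I$.
We have $X=O(s\ell)$ and $Z\le|\mathcal I|\ell+Y$. For large $\ell$ this
yields $Y=O(s^{3/2}\ell)$. Therefore some disk $A$ of $\mathcal I$ satisfies
$\W(\ol A,\partial V)=O(s^{-1/2}\ell)$.
\end{proof}

\section{Lifting wide rectangles}

We need to compare two consecutive levels. Consider the harmonic function on
$U_0\sm\ol{U^{k+1}}$ equal to $0$ on the inner boundary and to $1$ on the
outer one. Let $\tau_k$ be its maximum on $\partial U^k$.

Let $A$, $B$ be distinct disks of level $k$, and let $A'\subset A$,
$B'\subset B$ have level $k+1$. Denote the corresponding cylinders by $\Ac$,
$\Ac'$ and their circumferences by $C$, $C'$. Pulling the above function
back along the nest and using the maximum principle, we see that the height
in $\Ac'$ is at most $\tau_k$ on $\partial A$ and at least $1-\tau_k$ on
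$\partial B$. Hence the two heights differ by at most $\tau_k$, and, for
$\tau_k<1/2$,
\begin{equation}\label{e:close}
C'\ge(1-2\tau_k)^2C.
\end{equation}

\begin{prop}\label{p:lift}
For every $\kappa>0$ there is $L=L(d,\kappa)$ with the following property.
Suppose that $k\ge1$, the depth is at least $k+1$,
$\ell>\max(L,\ell_{k-1})$, and $\tau_k\le e^{-\pi\ell}$. Let $R$ be a
rectangle of width at least $\kappa\ell$ that joins two disks $A$, $B$ of
level $k$ and contains no critical values of $F$. Then some component of
$F^{-1}(R)$ is a rectangle joining $A'$ and $B'$.
\end{prop}

\begin{proof}
Implied constants depend only on $d$ and $\kappa$. We fix a small
$\delta>0$ and then take $\ell$ large in terms of $\delta$. We have
$\kappa\ell\le C<\ell$, and $C'\ge C-O(1)$ by \eqref{e:close}. Name the disks
so that the point $\infty\in\Ac$ has height $h\le1/2$, and choose the flat
coordinate $\zeta$ so that $\zeta(\infty)=ih$.

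Take a $(\delta^4,N)$-remote disk for $A$ from Lemma~\ref{l:remote}. It
contains $\ol B$, because $C>\delta^4\ell$. So its complement $E$ is a
continuum in $\Ac$ that contains $\infty$.

\smallskip\noindent\textbf{Step 1.} \emph{We have
$\log(1/h)=O(\delta^2\ell)$.}

For $h<r<1$, the union of $\ol A$ and the semicircle $|\zeta|=r$ separates
$B$ from $\infty$. So these semicircles leave every collar of $A$. This
gives $\frac1\pi\log(1/h)\le\ell$. Thus $\tau_k\le h$, and $\infty$ has
height at most $2h$ in $\Ac'$.

Add to $E$ the arc $\{|\zeta|=h,\ \pi/8\le\arg\zeta\le7\pi/8\}$, and let $V$
be the complementary component containing $A$. It is
$(2\delta^4,N)$-remote from $A$, and it contains $\ol B$. By
Lemma~\ref{l:pull}, its pullback $\wt V\supset A'$ under $F$ satisfies
$\W(\ol{A'},\partial\wt V)=O(\delta^2\ell)$. Since $\partial\wt V$ avoids
$\ol{B'}$, it follows that $\ol{B'}\subset\wt V$.

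The set $\wt E=\wh\C\sm\wt V$ is a continuum in $\Ac'$ containing $\infty$.
Consider the semicircles in $\Ac'$ centered at the boundary point below
$\infty$. Those that meet $\wt E$ have total width $O(\delta^2\ell)$. Hence,
for some $r=h\exp(O(\delta^2\ell))$, either $r\ge1$ or $\wt E$ lies under
the semicircle of radius $r$. In the second case the curves in $\Ac'$ from
$B'$ to $\wt E$ have width at most $\pi/\log(1/r)$.

On the other hand, follow the radial segments $\arg\zeta=\text{const}$ from
$B$ towards the added arc until they first hit $\partial V$. They form a
family of width at least $\frac{3\pi}4/\log(3/h)$. All but finitely many of
them have $D\ge2$ lifts starting on $\partial B'$. These lifts are pairwise
disjoint, lie in $\Ac'$, and end on $\wt E$. So in both cases
$\log(1/r)\le\frac23\log(3/h)$, and the claim follows.

\smallskip\noindent\textbf{Step 2.} \emph{We construct an almost extremal
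function.}

Let $J\subset\R/C\Z$ be the projection of $E$. The vertical segments over
$J$ show that $|J|\le\delta^4\ell$. Now add to $E$ the vertical segment from
$ih$ to $i/2$ and the block $J\times[\delta,1-\delta]$. Cutoff functions
supported in $\Ac$ show that these sets add $O(\log(1/h))$ and
$O((|J|+1)/\delta)$, respectively, to $\W(\ol A,E)$. From now on, $V$
denotes the complementary component of this new continuum that contains
$A$, and $\wt V\supset A'$ denotes its pullback under $F$. By Step~1, the
disk $V$ is $(O(\delta^2),N)$-remote from $A$. By Lemma~\ref{l:pull},
\begin{equation}\label{e:far}
\W(\ol{A'},\partial\wt V)=O(\delta\ell).
\end{equation}
As before, $\ol B\subset V$ and $\ol{B'}\subset\wt V$.

For $\delta<y<1-\delta$, the horizontal segment at height $y$ over the
complement of $J$ is a crosscut of $V$ separating $A$ from $B$. Ignore the
finitely many segments that contain critical values of $F$. The preimage in
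$\wt V$ of any other segment is a finite union of disjoint crosscuts, and it
separates $A'$ from $B'$. Since $\wt V$ is a disk, at least one of these
crosscuts separates $A'$ from $B'$ by itself. Call such crosscuts
\emph{essential}. They are linearly ordered from $A'$ to $B'$ and fill
finitely many bands. Measure sets of crosscuts by $dy$. Then the essential
crosscuts have total measure $\Lambda\ge1-2\delta$.

For $z\in\wt V$, let $p(z)$ be the measure of the set of essential crosscuts
that separate $z$ from $A'$. The function $p$ is continuous and is constant
on each component of $F^{-1}(\ol A\cup\ol B)$ in $\wt V$. It equals $0$ on
$\ol{A'}$ and $\Lambda$ on $\ol{B'}$. In the lifted flat metric, its
gradient has length $1$ on the bands and vanishes almost everywhere else.
Thus $\Dc(p)\le C\Lambda$.

Call a continuous function $v$ on $\wt V$ a \emph{competitor} if
$\Dc(v)<\infty$ and $v=p$ on $\ol{A'}\cup\ol{B'}$. A curve from $A'$ to $B'$
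either stays in $\wt V$ or reaches $\partial\wt V$. So \eqref{e:far} gives
$\Dc(v)\ge\Lambda^2(C-O(\delta\ell))$. Taking $v=p$, we get
$\Lambda=1+O(\delta)$. Consequently every competitor satisfies
\begin{equation}\label{e:almost}
\Dc(v)\ge\Dc(p)-O(\delta\ell).
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{One lift of $R$ carries almost all
the variation of $p$.}

By Lemma~\ref{l:strip}, the rectangle $R$ contains a strip $S$ of width
$w\ge\kappa\ell/3$ lying over an arc disjoint from $J$. Let $S_1,S_2,\dots$
be its lifts in $\wt V$. Their number is bounded in terms of $d$ and $N$. On
$S_j$, the function $p$ depends only on the height. Let $e_j\le1$ be the
measure of the set of essential crosscuts meeting $S_j$. Each crosscut meets
exactly one lift, and a vertical segment of that lift crosses it exactly
once. Therefore $\sum_je_j=\Lambda$, the values of $p$ on the two horizontal
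sides of $S_j$ differ by $e_j$, and $\Dc(p|_{S_j})=we_j$.

Suppose that a bounded function $v$ is constant on each horizontal side of
$S_j$. To \emph{straighten} $v$ on $S_j$, replace it by the linear function
of the height with the same two values. In the two unit squares at the ends
of $S_j$, interpolate linearly in the horizontal coordinate between this
function and $v$. The Dirichlet integral over these squares is then
$O(1)$ plus a bounded multiple of the integral for $v$.

Straightening $p$ on all the lifts lowers its Dirichlet integral by
$w\sum_je_j(1-e_j)-O(\delta\ell)$. By \eqref{e:almost}, we get
$\sum_je_j(1-e_j)=O(\delta)$. Hence one lift, say $S_1$, has
$e_1=1-O(\delta)$. It joins components $Z_0$, $Z_1$ of
$F^{-1}(\ol A\cup\ol B)$ such that $p(Z_0)=O(\delta)$ and
$p(Z_1)=\Lambda-O(\delta)$.

\smallskip\noindent\textbf{Step 4.} \emph{We have $Z_0=\ol{A'}$ and
$Z_1=\ol{B'}$.}

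Suppose that $Z_0\ne\ol{A'}$. Take a collar of $F(Z_0)$ of width less than
$\ell$, lift its potential to the preimage component containing $Z_0$, and
extend it by zero. By Lemma~\ref{l:basic}, the resulting function $\chi$
equals $1$ on $Z_0$, vanishes on $\ol{A'}\cup\ol{B'}\cup Z_1$, and satisfies
$\Dc(\chi)=O(\ell)$. Straighten $\max(p,\sqrt\delta\,\chi)$ on $S_1$. This
gives a competitor $v$ with
$$\Dc(v)\le\Dc(p)-we_1+w(\Lambda-\sqrt\delta)^2+O(\delta\ell)
\le\Dc(p)-2w\sqrt\delta+O(\delta\ell).$$
For small $\delta$ this contradicts \eqref{e:almost}. The same argument
applied to $\Lambda-p$ shows that $Z_1=\ol{B'}$. Thus the lift of $R$
containing $S_1$ joins $A'$ and $B'$.
\end{proof}

\section{Uniform bounds for deep nests}

\begin{dfn}[Bounded nests]
A nest is \emph{$\e$-bounded} if its depth is at least $3$,
$\md(U_0\sm\ol{U_q})\ge\e$, and $\diam U_0\le\e^{-1}\diam K$.
\end{dfn}

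The following lemma is a version of the usual compactness of
polynomial-like maps \cite[Chapter 5]{McM}.

\begin{lem}\label{l:compact}
Consider a sequence of $\e$-bounded nests, with return maps $F_n$ and disks
$U^k(n)$. Choose affine coordinates in which their sets $K$ contain $0$ and
have diameter $1$. After passing to a subsequence, there is a
polynomial-like map $G:W^1\to W^0$, of the same degree as the nests and with
smoothly bounded domains, such that:
\begin{enumerate}
\item $F_n\to G$ near $\ol{W^1}$, and $U^1(n)\Subset W^0\Subset U^0(n)$ with
margins independent of $n$;
\item $\md(W^0\sm\ol{W^1})>\e/2$ and $\diam K(G)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that the degree $D$ is constant. The disks $U^0(n)$ are
uniformly bounded. The annulus between $U^1(n)$ and $U^2(n)$ has modulus at
least $\e/D$, so $U^1(n)$ contains a fixed disk about $0$. Hence the Riemann
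maps of $U^0(n)$ and $U^1(n)$, based at $0$, converge along a subsequence.
In these coordinates $F_n$ is a Blaschke product whose zeros stay in a
compact subset of $\disk$, so it converges to a Blaschke product of degree
$D$. Also, $U^1(n)$ has bounded hyperbolic diameter in $U^0(n)$. Let $W^0$
be the image of $\{|z|<r\}$, with $r$ close to $1$, under the limiting
Riemann map of $U^0(n)$. Finally, every Hausdorff limit of the sets $K$ lies
between $J(G)$ and $K(G)$, so $\diam K(G)=1$.
\end{proof}

For large $n$, the pullbacks of $W^0$ form a new nest, which we call the
\emph{trimmed nest}. Its sets $W^k(n)$ satisfy
\begin{equation}\label{e:trim}
U^{k+1}(n)\subset W^k(n)\subset U^k(n).
\end{equation}
We write $W^k=G^{-k}(W^0)$. The next proposition is the main result of this
chapter.

\begin{prop}\label{p:improve}
There is $\e=\e(d)>0$ with the following property. Let $\e'>0$ be arbitrary,
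and consider a sequence of $\e'$-bounded nests whose depths tend to infinity
or are infinite. After passing to a subsequence, there is an integer $m$
such that each of these nests $(U_i)$ can be replaced by a $2\e$-bounded
nest $(\wh U_i)$ of the same polynomial, period and degree, with
$\ol{U^m_i}\subset\wh U^1_i$ for all $i$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{l:compact} and pass to the trimmed nests. The set $K(G)$ is
connected. The numbers $\ell_1$ are bounded, since $U_i$ is a collar of
$U_i^1$. So we may assume that each $\ell_k$, $k\ge1$, has a limit as
$n\to\infty$. These limits decrease to a number $\ell_\infty$. For fixed
$k$, the numbers $\tau_k$ converge to the corresponding number for $G$, and
the latter tends to $0$ as $k\to\infty$.

\smallskip\noindent\textbf{Step 1.} \emph{The number $\ell_\infty$ is
bounded in terms of $d$.}

Suppose that $\ell=2\ell_\infty$ is very large. Fix $k$ so large that, for
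each $j$ and all large $n$, we have $\ell_{k-1}<\ell<3\ell_{k+1}$ and
$\tau_k,\dots,\tau_{k+j}\le e^{-\pi\ell}$. By Lemmas~\ref{l:basic}(3)
and~\ref{l:rect}, two disks of level $k$ are joined by a rectangle $R_0$ of
width at least $\kappa\ell$ that avoids $\ol{\bU^k}$. Here $\kappa>0$
depends only on $d$.

Fix $j\ge2$ and let $n$ be large. Then $R_0$ contains no critical values of
$F_n^j$. Applying Proposition~\ref{p:lift} $j$ times, we get a rectangle
$R_j$ of the same width that joins two disks of level $k+j$, and on which
$F_n^j$ is injective. Let $U^{k+j}_i$ be one of these disks. The curve
$\partial U^j_i$ contains an arc $\sigma\subset R_j$ that separates the
horizontal sides of $R_j$. Every vertical segment of $R_j$ meets $\sigma$
and leaves $U_i$. Hence, for $\sigma'=P^i(\sigma)$,
\begin{equation}\label{e:mesh}
\kappa\ell\le\W(\ol\sigma,\partial U_i)\le D\,\W(\ol{\sigma'},\partial W^0).
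\end{equation}
The arc $\sigma'$ lies in $\partial W^j(n)$, and $F_n^{j-1}$ is injective on
it.

Now consider arcs of $\partial W^j$ on which $G^{j-1}$ is injective. Their
hyperbolic lengths in $W^0\sm K(G)$ do not exceed the length of
$\partial W^1$, and they approach $K(G)$ as $j\to\infty$. So their diameters
tend to $0$. For large $j$, and then large $n$, the arc $\sigma'$ is
therefore arbitrarily small. This contradicts \eqref{e:mesh}.

\smallskip\noindent\textbf{Step 2.} \emph{There is a definite neighborhood
of $K(G)$ with disjoint pullbacks.}

By Step 1, for some $k$ and all large $n$, the disk $U^k_0$ has a collar
$\Delta$ of width at most $\ell_*=\ell_*(d)$. Let $u$ be the extremal
function equal to $1$ on $\ol{U_0^{k+1}}$ and to $0$ outside $\Delta$. Its
pullback along the nest by $P^i$ does not exceed the harmonic function equal
to $1$ on $\ol{U_i^{k+1}}$ and to $0$ on any one other closed disk of level
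$k+1$. Hence the pullbacks of the disk $\{u>1/2\}$, for $0\le i<q$, are
pairwise disjoint. This disk contains an annulus of modulus at least
$1/(2\ell_*)$ around $K(G)$.

Let $\phi$ map $\C\sm K(G)$ conformally onto $\{\im\zeta>0\}/\Z$. It follows
that, for some $b=b(d)\in(0,1/2)$, the set $B=K(G)\cup\{\im\phi\le b\}$ has
diameter at most $2$ and lies in $\{u>1/2\}$ for all large $n$.

\smallskip\noindent\textbf{Step 3.} \emph{We construct the new nest.}

Constants in this step depend only on $d$; compare the passage from
pseudo-quadratic-like to quadratic-like maps in \cite{Kahn}. In the
coordinate $\phi$, the map $G$ lifts and extends by reflection to its
external map $H$. This is an analytic diffeomorphism of $\R$ with
$H(\zeta+1)=H(\zeta)+D$.

Fix $j$. The critical values of $F_n^j$ that lie in $B$ approach $K(G)$ as
$n\to\infty$. So the branches of $F_n^{-j}$ that converge near $K(G)$ to
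branches of $G^{-j}$ continue univalently over any given closed Jordan disk
in $B\sm K(G)$, and they omit $K(G)$. By Montel's theorem, $H^{-j}$ extends
to $\{|\im\zeta|<b\}$ and is univalent on each disk of radius $b$ centered
on $\R$. By the Koebe theorem, $H^{-j}$ has bounded distortion on intervals
of length $D$, uniformly in $j$.

Cut $\R$ into unit intervals, starting from a fixed point of $H$. The
$H^{-j}$-image of each of them consists of $D\ge2$ images under $H^{-j-1}$,
of comparable lengths. Hence $(H^{-j})'$ decays exponentially, and
$(H^s)'\ge3$ on $\R$ for some $s=s(d)$. Set $\Theta=\sum_{j<s}H^j$, so that
$\Theta\circ H-\Theta=H^s-\mathrm{id}$. In a strip of definite height above
$\R$, the map $\Theta$ is univalent, $\im\Theta(\zeta)$ is comparable to
$\im\zeta$, and $\im H^s(\zeta)\ge2\im\zeta$. So there are constants
$\beta,c>0$ such that the curve $\im\Theta=\beta$ bounds a disk
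$\wh U_0\subset B$ around $K(G)$, and the $H^{-1}$-image of this curve lies
in $\{\im\Theta\le(1-c)\beta\}$. The annulus between the two curves has
modulus at least $3\e$, for some $\e=\e(d)<1/4$.

For large $n$, the component of $F_n^{-1}(\wh U_0)$ containing $K(G)$ has
degree $D$, and its boundary is close to the inner curve. By Step~2, the
pullbacks of $\wh U_0$ form a nest. It remains to choose $m$ so large that
$\ol{W^m}$ lies inside the inner curve. Then $U^{m+t}\subset\wh U^{1+t}$ for
all $t\ge0$, so the new nests are deep and $2\e$-bounded.
\end{proof}

\textbf{From now on, $\e$ denotes the constant from
Proposition~\ref{p:improve}.}

\chapter{Primitive copies and their polydisk covers}\label{c:copies}

\section{Small Julia sets and markings}

We begin with known facts. Let $P_0\ne z^d$ be a primitive center. Let $T$
be the set of its bounded Fatou components that contain critical points,
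equipped with the first entry map $T\to T$.

\begin{thm}[\cite{IK,SW}]\label{t:iksw}
The following holds.
\begin{enumerate}
\item The set $\Cc(P_0)$ is compact and connected.
\item Let $P\in\Cc(P_0)$. To each bounded Fatou component $O$ of $P_0$
corresponds a full continuum $K_P(O)\subset K(P)$, a small Julia set. These
sets are pairwise disjoint, and $P$ maps $K_P(O)$ onto $K_P(P_0(O))$ with
the degree of $P_0|_O$. If $O$ has period $q$, then $K_P(O)$ is the filled
Julia set of a polynomial-like restriction of $P^q$. Each $K_P(O)$ is the
intersection of a decreasing sequence of puzzle pieces, bounded by
equipotentials and rational rays, that move continuously with
$P\in\Cc(P_0)$.
\item Straightening the first entry maps between the sets $K_P(O)$,
$O\in T$, gives a tuple $\mathrm{St}(P)=(f_O)_{O\in T}$ of monic centered
polynomials acting on $T\times\C$ with bounded critical orbits. The map
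$\mathrm{St}$ is injective on $\Cc(P_0)$.
\item Straightening respects the combinatorics. If $P_1\in\Cc(P_0)$ is a
primitive center and $P\in\Cc(P_1)$, then the rational lamination of
$\mathrm{St}(P)$ contains that of $\mathrm{St}(P_1)$, and the hybrid
conjugacy takes the small Julia sets associated with $P_1$ to the
corresponding small Julia sets associated with $\mathrm{St}(P_1)$.
\end{enumerate}
\end{thm}

Connectedness and the puzzle are taken from \cite{SW}, and the rest from
\cite{IK}. The definition of $\mathrm{St}$ involves a choice of internal
angles for $P_0$, which we fix.

\textbf{In the rest of this chapter, $P_0$ is a cyclic primitive center of
period $q\ge2$.} Let $O_0,\dots,O_{q-1}$ be its periodic Fatou components,
with $P_0(O_{i+1})=O_i$. Let $D$ be the degree of $P_0^q$ on $O_0$. For
$P\in\Cc(P_0)$, all critical values lie in the disjoint sets $K_P(O_i)$. So
a small enough polynomial-like restriction gives a nest of infinite depth
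with $K=K_P(O_0)$. We call such nests \emph{natural}.

\begin{proof}[Proof of the Theorem on Uniform Bounds]
A natural nest is $\e'$-bounded for some $\e'>0$. Apply
Proposition~\ref{p:improve} to the constant sequence. The new
polynomial-like map has the same degree, and its filled Julia set contains
$K_P(O_0)$. So the two filled Julia sets are equal, and the new nest is
natural. Finally, any periodic component may be chosen as $O_0$.
\end{proof}

We will deform $P$ outside $\Mc_d$, where rational laminations are not
available. The next definition keeps track of the combinatorics there. It is
a version of the homotopy semiconjugacies of Ishii and Smillie \cite{IS}.
Let $X$ be the closure in $\C$ of the basin of infinity of $P_0$.

\begin{dfn}[Marked nests]
Let $P\in\Poly_d$. A nest of period $q$ and depth at least $1$ is
\emph{marked} if there is a continuous map
$h:X\to\C\sm P^{-1}(\ol{\bU^0})$ with two properties. Near $\infty$, it is
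the B\"ottcher conjugacy from $P_0$ to $P$ tangent to the identity. The maps
$P\circ h$ and $h\circ P_0$ are homotopic in $\C\sm\ol{\bU^1}$ relative to a
neighborhood of $\infty$.
\end{dfn}

\begin{lem}\label{l:mark}
The following holds.
\begin{enumerate}
\item If $P$ is slightly perturbed and $U_0$ is kept fixed, then the
perturbed nest is marked if and only if the original nest is.
\item Suppose that two nests of $P$ satisfy $\ol{U_i^m}\subset\wh U_i^1$ for
all $i$, and the first has depth at least $m+1$. Then both or neither of
them are marked.
\item Natural nests are marked.
\item If $P$ is postcritically finite and has a marked nest of infinite
depth, then $P\in\Cc(P_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Along a short path of polynomials, the sets $P^{-1}(\ol{\bU^0})$ and
$\ol{\bU^1}$ move by isotopies of the plane, which we choose to follow the
B\"ottcher coordinates near $\infty$. Transport $h$ by the first isotopy.
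Then $P\circ h$ and $h\circ P_0$ vary continuously in the complement of
$\ol{\bU^1}$, so they remain homotopic.

(2) In the definition, replace the sets $P^{-1}(\ol{\bU^0})$ and
$\ol{\bU^1}$ of either nest by $P^{-1}(\ol{\bU^m})$ and $\ol{\bU^{m+1}}$.
All critical values lie in $\bU^m$, so each of the larger disks contains
exactly one of the smaller ones. Hence the inclusions of the complements are
homotopy equivalences, and the condition does not change.

(3) For $P=P_0$, push the inclusion of $X$ off $P_0^{-1}(\ol{\bU^0})$,
keeping it away from the preimage of the superattracting cycle. This gives a
marking. By (2), all natural nests of a given polynomial are marked or
unmarked together. By Theorem~\ref{t:iksw}(2), small Julia sets depend upper
semicontinuously on $P\in\Cc(P_0)$, so a natural nest stays natural under a
small perturbation within $\Cc(P_0)$. The claim now follows from (1) and the
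connectedness of $\Cc(P_0)$.

(4) The postcritical set lies in $\bU^1$. Lifting the homotopy repeatedly,
we get maps $h_0=h,h_1,\dots$ with $P\circ h_{n+1}=h_n\circ P_0$. For some
$t>0$, the map $h_n$ is the B\"ottcher conjugacy on $\{g_{P_0}\ge td^{-n}\}$.
Take two rational rays of $P_0$ that land together. Let $\gamma_n$ be the
arc in their closure on which $g_{P_0}\le td^{-n}$. The path $h_n(\gamma_n)$
joins the corresponding rays of $P$ at potential $td^{-n}$. It is a
$P^n$-lift of $h(P_0^n(\gamma_n))$, which is one of finitely many paths
avoiding the postcritical set. Since $P$ expands its orbifold metric,
$\diam h_n(\gamma_n)\to0$. So the two rays of $P$ land together.
\end{proof}

\section{Almost closed critical orbits}

Let $\mathcal P\cong\C^{d-1}$ be the space of monic centered polynomials
with labeled critical points $c_1,\dots,c_{d-1}$. Label the critical points
of $P_0$, and define $i_j\in\{0,\dots,q-1\}$ by $P_0(c_j)\in O_{i_j}$. On
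$\mathcal P$ set $F=P^q$ and $z_j=P^{i_j+1}(c_j)$.

We need a unit of length that depends holomorphically on the parameter. Let
$\Xc$ be the algebraic set of pairs $x=(P,\Pi)$, where $P\in\mathcal P$ and
$\Pi$ is a monic divisor of $F'$ of degree $D-1$. It is finite over
$\mathcal P$. Let $a(x)$ be the value of the polynomial $F'/\Pi$ at $z_1$.

\begin{dfn}[Nests carrying a point]
A nest of $P$ of period $q$ and degree $D$ \emph{carries} $x=(P,\Pi)$ if it
is marked, $P(c_j)\in U_{i_j}$ for all $j$, and the roots of $\Pi$ are the
critical points of $F$ in $U_q$, with their multiplicities.
\end{dfn}

Near such a point $x$, the projection $\Xc\to\mathcal P$ is biholomorphic,
since $\Pi$ and $F'/\Pi$ are coprime. The product $|a(x)|(\diam K)^{D-1}$ is
invariant under affine changes of coordinate. By Lemma~\ref{l:compact},
there is therefore $c_*=c_*(d)$ such that
\begin{equation}\label{e:scale}
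c_*^{-1}\le|a(x)|(\diam K)^{D-1}\le c_*
\end{equation}
whenever an $(\e/2)$-bounded nest carries $x$.

Fix integers $k_j$, $k'_j$ with $0\le k'_j\le k_j-3$, and define a
polynomial map $\Phi:\Xc\to\C^{d-1}$ by
$$\Psi_j=F^{k_j}(z_j)-F^{k'_j}(z_j),\qquad\Phi_j=a\,\Psi_j^{D-1}.$$
We use the maximum norm on $\C^{d-1}$.

\begin{lem}\label{l:self}
There is $\eta>0$, depending only on $d$, with the following property.
Suppose that $\|\Phi(x)\|<\eta$ and that $x$ is carried by an
$(\e/2)$-bounded nest with $z_j\in U^{k_j}$ for all $j$. Then $x$ is carried
by a $2\e$-bounded nest with $z_j\in\wh U^{k_j+2}$ for all $j$.
\end{lem}

\begin{proof}
Consider a sequence of counterexamples with $\Phi\to0$. The center and the
integers $k_j$, $k_j'$ may vary along the sequence. Apply
Lemma~\ref{l:compact} and fix $j$. By \eqref{e:scale}, we may assume that
the points $y_n=F_n^{k_j}(z_j)$ and $y'_n=F_n^{k'_j}(z_j)$ have a common
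limit $y$. Since $y'_n\in U^3(n)$, we have $y\in\ol{W^2}$ by
\eqref{e:trim}.

Suppose that $y\in\ol{W^t}$ for some $t\ge2$. Then
$y_n\in W^{t-1}(n)\subset U^{t-1}(n)$ for large $n$. Since $k_j-k_j'\ge3$,
it follows that $y'_n\in U^{t+2}(n)\subset W^{t+1}(n)$, and so
$y\in\ol{W^{t+1}}$. By induction, $y\in K(G)$.

Hence $z_j\in U^{k_j+t_n}(n)$ for all $j$, where $t_n\to\infty$. In
particular, the depths tend to infinity, and Proposition~\ref{p:improve}
applies. The new return maps have the same critical points, the new nests
are marked by Lemma~\ref{l:mark}(2), and $z_j\in\wh U^{k_j+t_n-m}$. For
large $n$ this is a contradiction.
\end{proof}

Let $\Omega$ be the set of all $x\in\Xc$ such that $\|\Phi(x)\|<\eta$ and
$x$ is carried by an $\e$-bounded nest with $z_j\in U^{k_j+2}$ for all $j$.

\begin{lem}\label{l:proper}
The set $\Omega$ is a complex manifold of dimension $d-1$, or is empty. On
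$\Omega$ we have $g(P)=O(d^{-q})$, with a constant depending only on $d$.
The map $\Phi:\Omega\to\eta\,\disk^{d-1}$ is proper and has finite fibers.
\end{lem}

\begin{proof}
By Lemmas~\ref{l:self} and~\ref{l:mark}(1), the set $\Omega$ is open in
$\Xc$. So it is locally biholomorphic to $\mathcal P$.

We claim that $\Omega$ is closed in $\{\|\Phi\|<\eta\}$. Let $x_n\in\Omega$
converge to a point $x$ of this set. By \eqref{e:scale}, the diameters of
the sets $K$ are bounded below. They are bounded above since $K\subset K(P)$.
So Lemma~\ref{l:compact} applies without rescaling. The trimmed nests
converge to an $(\e/2)$-bounded nest of the limiting polynomial; its disks
have disjoint closures thanks to the margins in that lemma. By
Lemma~\ref{l:mark} it carries $x$, and
$z_j\in\ol{W^{k_j+1}}\subset W^{k_j}$. By Lemma~\ref{l:self}, $x\in\Omega$.

The set $\{g_P\le g(P)\}$ is a continuum of capacity $e^{g(P)}$, so
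$\diam K(P)\le4e^{g(P)}$. Since $g_P$ is the logarithmic potential of a
probability measure on $K(P)$, every $\e$-bounded nest satisfies
\begin{equation}\label{e:green}
g_P\le g(P)+\log(4+4/\e)\quad\text{on }U_0.
\end{equation}
On $\Omega$ we have $F(z_j)\in U_0$ for all $j$. Hence
$d^qg(P)\le g(P)+\log(4+4/\e)$, which is the required estimate.

Sublevel sets of $g$ are compact \cite{BH}, so $\Omega$ is bounded in $\Xc$.
Together with the claim, this shows that $\Phi$ is proper. Its fibers are
compact analytic subsets of an affine space, hence finite.
\end{proof}

\section{Counting the zeros}

The degree of $\Phi$ on $\Omega$ is the number of its zeros, counted with
multiplicity. In this section we assume that all $k_j$ are at most $k_*$.
The word ``bounded'' means bounded in terms of $d$ and $k_*$.

\begin{lem}\label{l:count}
The number of zeros of $\Phi$ in $\Omega$ is bounded.
\end{lem}

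\begin{proof}
At a zero, each $z_j$ has a finite orbit under $F|_{U_q}$. So $P$ is
postcritically finite and the nest has infinite depth. By
Lemma~\ref{l:mark}(4), $P\in\Cc(P_0)$. The critical orbits of
$\mathrm{St}(P)$ have bounded length. In degree $d$, there are finitely many
possibilities for the map $T\to T$ and the degrees of the $f_O$. For each of
them, the tuples with critical orbits of bounded length form a compact
algebraic set, hence a finite set. By Theorem~\ref{t:iksw}(3), there are
boundedly many possibilities for $P$.

It remains to see that $P\in\mathcal P$ determines $\Pi$. Consider two nests
carrying zeros over $P$, with filled Julia sets $K$ and $\wh K$. The set
$K\cap\wh K$ is connected by \cite[Theorem 6.13]{McM}. It contains the
$F$-orbits of all $z_j$, hence the critical values of both return maps. Its
preimage under either return map is therefore the component of
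$F^{-1}(K\cap\wh K)$ containing $z_1$. So the return maps have the same
critical points.
\end{proof}

To bound the multiplicities, we use the infinitesimal form of Thurston's
rigidity theorem.

\begin{thm}[\cite{DH93}; see also \cite{LSS}]\label{t:inf}
Let $P_*\in\mathcal P$ be postcritically finite. Consider all the equalities
$P^s(c_i)=P^t(c_j)$, with $s,t\ge0$, that hold at $P_*$. No nonzero tangent
vector to $\mathcal P$ at $P_*$ preserves all of them to first order.
\end{thm}

\begin{lem}\label{l:mult}
The multiplicity of every zero of $\Phi$ in $\Omega$ is bounded.
\end{lem}

\begin{proof}
Let the zero lie over $P_*\in\mathcal P$. It suffices to bound the
multiplicity of $\Psi$ at $P_*$. We will find a bounded integer $L$ such
that, along every analytic arc through $P_*$, the order of $\Psi$ is at most
$L$ times the order of $P-P_*$. Then the $L$-th power of the maximal ideal
lies in the integral closure of the ideal $(\Psi_1,\dots,\Psi_{d-1})$, and
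the multiplicity is at most $L^{d-1}$ \cite[Chapters 6, 7 and 11]{HS}.

View the arc as a single polynomial $P$ over the field of Puiseux series,
with its non-archimedean absolute value. Its reduction is $P_*$, and it does
not increase distances in the closed unit ball. Let $\gamma\in(0,1)$ be any
upper bound for the numbers $|\Psi_j|$. The postcritical cycles of $P_*$ are
repelling or superattracting, so they continue to cycles of $P$. Let $Y$ be
the union of these cycles and the orbit segments from $c_j$ to
$F^{k_j}(z_j)$. Since the multipliers are not roots of unity, the last point
of each segment is within $\gamma$ of one of the cycles. Thus $P(Y)$ lies
within $\gamma$ of $Y$.

Call a residue class \emph{critical} if it reduces to a critical point of
$P_*$. Among $q$ consecutive points of a critical orbit of $P_*$, at most
$d-1$ are critical. So boundedly many points of $Y$ lie in critical classes.
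Let $\Sigma$ be the set of distances between two points of $Y$ in the same
critical class. Its cardinality is bounded. On the other classes $P$ is an
isometry. By iterating, we see that the distance between \textbf{any} two
points of $Y\cup P(Y)$ in the same class is in $\Sigma$ or is at most
$\gamma$.

Set $L=d^{|\Sigma|+1}$. By the pigeonhole principle, there is $r$ with
$\gamma^{1/d}\le r\le\gamma^{1/L}$ such that $\Sigma$ avoids the interval
$(r^d,r]$. We claim that no element of $\Sigma$ exceeds $r$. Otherwise, let
$\rho=|y-y'|$ be the least such element, where $y,y'\in Y$ lie in one
critical class. The polynomial $P$ is monic, so it maps the closed ball of
radius $\rho$ about $y$ onto a ball of radius $\rho'$ with
$\rho^d\le\rho'<\rho$. By the choice of $\rho$, we have
$|P(y)-P(y')|\le r^d<\rho'$. Rescale both balls to the unit ball, with $y$
and $P(y)$ at the origin, and reduce. We get a non-constant complex
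polynomial with two distinct zeros. It has a nonzero critical value. Hence
$P$ has a critical point $c$ with $|P(c)-P(y)|=\rho'$. But
$r^d<\rho'<\rho$, contrary to the choice of $r$ and $\rho$.

Thus points of $Y$ with the same reduction are within $r^d$ of each other.
If $|P-P_*|>r$ in the coordinates of $\mathcal P$, then the leading term of
$P-P_*$ is a tangent vector excluded by Theorem~\ref{t:inf}. Therefore
$|P-P_*|\le\gamma^{1/L}$, as desired.
\end{proof}

\begin{proof}[Proof of the Theorem on Polydisk Covers]
Let $P\in\Cc(P_0)$. It has a natural $2\e$-bounded nest, which is marked by
Lemma~\ref{l:mark}(3). With a suitable labeling of the critical points, this
nest carries a point $x\in\Xc$. All the points $F^{3s}(z_j)$, $s\ge0$, lie
in $K$. By \eqref{e:scale} and the pigeonhole principle, there are multiples
of three $k'_j<k_j\le k_*$ such that $\|\Phi(x)\|<\eta/2$. Here $k_*$
depends only on $d$.

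Take the disjoint union of the manifolds $\Omega$ over all such choices of
$k_j$, $k_j'$, with the maps $\Phi/\eta$ and the projections to $\Poly_d$.
By Lemmas~\ref{l:proper}, \ref{l:count} and~\ref{l:mult}, it has all the
required properties.
\end{proof}

\chapter{Applications: spaces of dendritic polynomials}\label{c:appl}

In this chapter $(P_n)$ is a primitive tower and $\Fc=\bigcap_n\Cc(P_n)$. By
Theorem~\ref{t:iksw}(1), the set $\Fc$ is a non-empty continuum. For
$P\in\Fc$, the small Julia sets associated with $P_n$ are said to be of
\emph{generation $n$}. Each set of generation $n+1$ lies in a set of
generation $n$.

\section{Towers of cyclic centers}

Assume in this section that every $P_n$ is cyclic, of period $q_n\ge2$.

\begin{lem}\label{l:shrink}
Let $P\in\Fc$. Then the supremum of the diameters of all small Julia sets of
generation $n$ tends to $0$.
\end{lem}

\begin{proof}
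Take a natural $\e$-bounded nest of generation $n$. The annulus $U^1\sm K$
has modulus at least $\e/D$ and contains no postcritical points. Any small
Julia set of generation $n$ first lands on $K$ with degree at most
$2^{d-1}$. So it is surrounded by an annulus of modulus at least $\e/4^d$
inside a preimage of $U^1$. By \eqref{e:green}, $g_P=O(d^{-q_n})$ on this
preimage. If the lemma failed, then $g_P$ would vanish on a disk centered at
a point of $J(P)$, which is impossible.
\end{proof}

\begin{thm}\label{t:cyclic}
The set $\Fc$ is a single point.
\end{thm}

\begin{proof}
Apply the Theorem on Polydisk Covers to $P_n$, and let
$Z_n\subset\Poly_d\times\disk^{d-1}$ be the image of $(\pi,\Phi)$. These are
uniformly bounded analytic sets of pure dimension $d-1$ that cover the
polydisk with at most $N$ sheets. By Bishop's theorem \cite[\S15]{Chi}, a
subsequence converges to an analytic set $Z$ of the same kind. In
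particular, $Z$ has finitely many irreducible components. Since
$q_n\to\infty$, the projection of $Z$ to $\Poly_d$ lies in $\Mc_d$. This
projection contains $\Fc$, because each $P\in\Fc$ appears in every $Z_n$
over $\frac12\disk^{d-1}$.

Over a holomorphic disk in $\Mc_d$, the B\"ottcher coordinates define a
holomorphic motion of the basin of infinity. By the $\la$-lemma it extends
to the Julia set, so the rational lamination is constant on the disk. Any
two points of an irreducible analytic set are joined by a chain of
holomorphic disks. Hence, if the projection of an irreducible component of
$Z$ meets $\Fc$, then it lies in $\Fc$. So $\Fc$ is a union of finitely many
such projections.

Let $\varphi$ be a coordinate function on $\Poly_d$. On each irreducible
component of $Z$, it is either constant or open. Therefore the continuum
$\varphi(\Fc)\subset\C$ is the union of an open set and a finite set. Its
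boundary is finite, so it is a point.
\end{proof}

The last paragraph is a version of the classical argument that compares an
open quasiconformal class with a closed combinatorial class; see \cite{Lyu}.

\section{Arbitrary primitive towers}

We are ready to prove the main result.

\begin{proof}[Proof of the Rigidity Theorem]
The number of cycles of small Julia sets of generation $n$ does not decrease
with $n$ and is at most $d-1$. The number of critical points in these
cycles, counted with multiplicity, does not increase. Discarding finitely
many terms of the tower, we may assume that both numbers are constant and
that $P_1\ne z^d$.

Let $T$ and $\mathrm{St}(P)=(f_O)$ be associated with $P_1$. For a periodic
$O\in T$, let $Q(P)$ be the first return map of $\mathrm{St}(P)$ to
$\{O\}\times\C$. It is a monic centered polynomial. By our assumption, the
polynomials $Q(P_n)$ are cyclic primitive centers. By
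Theorem~\ref{t:iksw}(4) they form a primitive tower, and
$Q(P)\in\bigcap_n\Cc(Q(P_n))$ for every $P\in\Fc$.

\smallskip\noindent\textbf{Step 1.} \emph{The set $\Fc$ is a single point.}

By Theorem~\ref{t:cyclic}, the polynomial $Q=Q(P)$ does not depend on
$P\in\Fc$. A polynomial has at most one decomposition into monic centered
factors of prescribed degrees greater than one. So the maps $f_O$ with
periodic $O$ do not depend on $P$.

Now let $O\in T$ be non-periodic. By induction, assume that there are
finitely many possibilities for the maps over the forward images of $O$. Use
these maps to send the critical values of $f_O$ to a periodic plane, with
return map $Q$. By Theorem~\ref{t:iksw}(4), for each $n$ they land in the
union of at most $d-1$ small Julia sets of $Q$ of generation $n$, and these
sets do not depend on $P$. By Lemma~\ref{l:shrink}, there are finitely many
possibilities for the critical values of $f_O$. Only finitely many monic
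centered polynomials of a given degree have given critical values. Thus
$\mathrm{St}(\Fc)$ is finite. Since $\mathrm{St}$ is injective and $\Fc$ is
connected, $\Fc$ consists of one polynomial $P$.

\smallskip\noindent\textbf{Step 2.} \emph{The polynomial $P$ is dendritic.}

Attracting, parabolic and Cremer cycles, as well as boundaries of periodic
Siegel disks, lie in the limit set of the critical orbits. For each $n$,
this set lies in the union of the periodic small Julia sets of generation
$n$. These are pairwise disjoint, and their periods tend to infinity. So
there are no such cycles or disks.

\smallskip\noindent\textbf{Step 3.} \emph{The semiconjugacy of
Theorem~\ref{t:kiwi} is injective.}

Suppose that it has a non-degenerate fiber $Z$, and fix $n$. Boundaries of
puzzle pieces meet $J(P)$ only at points whose fibers are singletons. So
every small Julia set is a union of fibers. Let $\mathcal K$ be the union of
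the finitely many sets of generation $n$ that meet the critical orbits.

Assume that $Z$ lies in no set of generation $n$, and take $z\in Z$. If the
limit set of $z$ were contained in $\mathcal K$, then the orbit of $z$ would
converge to a cycle of small Julia sets. It would then stay in the domain of
a polynomial-like restriction and hence land in that cycle. So the orbit of
$z$ accumulates at a point $y\notin\mathcal K$. The fiber of $y$ is a full
continuum, and it has Jordan neighborhoods $B'\Subset B$ disjoint from
$\mathcal K$. By the upper semicontinuity of fibers, $P^t(Z)\subset B'$ for
infinitely many $t$. All inverse branches of $P^t$ are univalent on $B$, and
the diameters of their images of $B'$ tend to zero by the Shrinking Lemma
\cite{LM}. This is a contradiction.

Thus $Z$ lies in a small Julia set of every generation. Some iterate of $Z$
lies in a periodic set $K_P(O)$ with $O\in T$. Its image under the hybrid
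conjugacy is a non-degenerate continuum that lies in a small Julia set of
$Q$ of every generation. This contradicts Lemma~\ref{l:shrink}. Hence the
semiconjugacy is a homeomorphism, and $J(P)$ is a dendrite.
\end{proof}

\backmatter

\begin{thebibliography}{MTTV97}

\bibitem[Ada16]{Ad} J. Adams, \emph{Infinitely primitively renormalizable
polynomials of bounded type}, Ph.D. thesis, Stony Brook University, 2016.

\bibitem[BOPT20]{BOPT} A. Blokh, L. Oversteegen, R. Ptacek, V. Timorin,
\emph{Laminational models for some spaces of polynomials of any degree},
Mem. Amer. Math. Soc. \textbf{265} (2020); arXiv:1401.5123.

\bibitem[BOT26]{BOT} A. Blokh, L. Oversteegen, V. Timorin, \emph{Root
laminations of arbitrary degree}, arXiv:2604.23607.

\bibitem[BOTW23]{BOTW} A. Blokh, L. Oversteegen, V. Timorin, Yimin Wang,
\emph{A model of the cubic connectedness locus}, arXiv:2304.11516.

\bibitem[BH88]{BH} B. Branner, J. H. Hubbard, \emph{The iteration of cubic
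polynomials, Part I}, Acta Math. \textbf{160} (1988).

\bibitem[Che10]{Che} D. Cheraghi, \emph{Combinatorial rigidity for some
infinitely renormalizable unicritical polynomials}, Conform. Geom. Dyn.
\textbf{14} (2010).

\bibitem[Chi89]{Chi} E. M. Chirka, \emph{Complex analytic sets}, Kluwer,
1989.

\bibitem[DH85]{DH85} A. Douady, J. H. Hubbard, \emph{On the dynamics of
polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985).

\bibitem[DH93]{DH93} A. Douady, J. H. Hubbard, \emph{A proof of Thurston's
topological characterization of rational functions}, Acta Math.
\textbf{171} (1993).

\bibitem[Dud25]{Dud} D. Dudko, \emph{On the MLC conjecture and the
renormalization theory in complex dynamics}, arXiv:2512.24171.

\bibitem[DL23]{DL} D. Dudko, M. Lyubich, \emph{MLC at Feigenbaum points},
arXiv:2309.02107.

\bibitem[Har11]{HP} S. Har-Peled, \emph{A simple proof of the existence of a
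planar separator}, arXiv:1105.0103.

\bibitem[Hen03]{Hen} C. Henriksen, \emph{The combinatorial rigidity
conjecture is false for cubic polynomials}, Trans. Amer. Math. Soc.
\textbf{355} (2003).

\bibitem[HS06]{HS} C. Huneke, I. Swanson, \emph{Integral closure of ideals,
rings, and modules}, Cambridge University Press, 2006.

\bibitem[Ino09]{Inou} H. Inou, \emph{Combinatorics and topology of
straightening maps II: discontinuity}, arXiv:0903.4289.

\bibitem[IK12]{IK} H. Inou, J. Kiwi, \emph{Combinatorics and topology of
straightening maps, I: compactness and bijectivity}, Adv. Math.
\textbf{231} (2012).

\bibitem[IS10]{IS} Y. Ishii, J. Smillie, \emph{Homotopy shadowing}, Amer. J.
Math. \textbf{132} (2010).

\bibitem[Kah06]{Kahn} J. Kahn, \emph{A priori bounds for some infinitely
renormalizable quadratics: I. Bounded primitive combinatorics},
arXiv:math/0609045.

\bibitem[KL08]{KL2} J. Kahn, M. Lyubich, \emph{A priori bounds for some
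infinitely renormalizable quadratics: II. Decorations}, Ann. Sci. \'Ecole
Norm. Sup. \textbf{41} (2008).

\bibitem[KL09a]{KL} J. Kahn, M. Lyubich, \emph{The Quasi-Additivity Law in
conformal geometry}, Ann. of Math. \textbf{169} (2009).

\bibitem[KL09b]{KL3} J. Kahn, M. Lyubich, \emph{A priori bounds for some
infinitely renormalizable quadratics: III. Molecules}, in: Complex Dynamics:
Families and Friends, A K Peters, 2009.

\bibitem[KL26]{KL4} J. Kahn, M. Lyubich, \emph{A priori bounds for some
infinitely renormalizable quadratic: IV. Elephant Eyes}, arXiv:2601.21905.

\bibitem[Kiw04]{Kiwi} J. Kiwi, \emph{Real laminations and the topological
dynamics of complex polynomials}, Adv. Math. \textbf{184} (2004).

\bibitem[KSS07]{KSS} O. Kozlovski, W. Shen, S. van Strien, \emph{Rigidity
for real polynomials}, Ann. of Math. \textbf{165} (2007).

\bibitem[KvS09]{KvS} O. Kozlovski, S. van Strien, \emph{Local connectivity
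and quasi-conformal rigidity of non-renormalizable polynomials}, Proc.
London Math. Soc. \textbf{99} (2009).

\bibitem[LSS19]{LSS} G. Levin, W. Shen, S. van Strien, \emph{Transversality
for critical relations of families of rational maps: an elementary proof},
in: New Trends in One-Dimensional Dynamics, Springer, 2019.

\bibitem[Lyu97]{Lyu} M. Lyubich, \emph{Dynamics of quadratic polynomials,
I--II}, Acta Math. \textbf{178} (1997).

\bibitem[LM97]{LM} M. Lyubich, Y. Minsky, \emph{Laminations in holomorphic
dynamics}, J. Differential Geom. \textbf{47} (1997).

\bibitem[McM94]{McM} C. McMullen, \emph{Complex dynamics and
renormalization}, Ann. of Math. Studies \textbf{135}, Princeton University
Press, 1994.

\bibitem[MTTV97]{MTTV} G. Miller, S.-H. Teng, W. Thurston, S. Vavasis,
\emph{Separators for sphere-packings and nearest neighbor graphs}, J. ACM
\textbf{44} (1997).

\bibitem[SW21]{SW} W. Shen, Yimin Wang, \emph{Primitive tuning via
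quasiconformal surgery}, Israel J. Math. \textbf{245} (2021).

\bibitem[Wan26]{Wang} Yueyang Wang, \emph{On the combinatorial rigidity for
polynomials with attracting cycles}, arXiv:2603.06277.

\end{thebibliography}

\end{document}
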